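# $\pi_2$-Finiteness and Torus Quotients for Cocompact Manifolds of Bounded Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complete simply connected $n$-manifolds $X$ with $|\sec_X|\le 1$, $\operatorname{diam}(X/\operatorname{Isom}(X))\le d$ and $H^2(X;\mathbb Z)=0$ have finitely many diffeomorphism types. This extends a theorem of Rong and Yao on universal covers of closed manifolds with $\pi_2=0$. For universal covers of closed manifolds of bounded curvature and diameter, we also obtain two results with no topological hypothesis. Each such cover is the quotient of one of finitely many manifolds by a free torus action. Among those containing a unit ball of volume at least $v$, the number of diffeomorphism types is at most polynomial in $1/v$. The last result answers a question of Rong and Yao.

## 0. Introduction

Finiteness theorems measure how far bounds on curvature and size determine a manifold. Let $\mathcal M(n,d)$ be the class of closed Riemannian $n$-manifolds $M$ with
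$$|\sec_M|\le 1,\qquad \operatorname{diam}(M)\le d.$$
The model result is due to Cheeger.

**Theorem 0.1** ([Ch], [Pe]). *For each $v>0$, the manifolds in $\mathcal M(n,d)$ of volume at least $v$ have finitely many diffeomorphism types.*

Fang–Rong and Petrunin–Tuschmann found that a topological condition can replace the volume bound.

**Theorem 0.2.**

(0.2.1) ([FR1,2], [PT]) *The simply connected manifolds in $\mathcal M(n,d)$ with finite $\pi_2$ have finitely many diffeomorphism types.*

(0.2.2) ([PT]) *There are finitely many closed manifolds such that every simply connected manifold in $\mathcal M(n,d)$ is the quotient of one of them by a free torus action.*

In [FR2], (0.2.1) is extended to finite fundamental groups of bounded exponent. Lens spaces show that it fails for arbitrary fundamental groups. Rong and Yao therefore passed to the universal cover $\tilde M$.

**Theorem 0.3** ([RY]). *The universal covers of the manifolds in $\mathcal M(n,d)$ with $\pi_2=0$ have finitely many diffeomorphism types.*

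They asked whether the condition $\pi_2=0$ can be replaced by $\operatorname{vol}(B_1(\tilde p))\ge v$ for some $\tilde p\in\tilde M$. Wang [Wa] recently proved that such non-collapsed universal covers have finitely many *homeomorphism* types, and his theorem needs only the lower curvature bound.

Our first result strengthens Theorem 0.3 in two ways. The deck group is replaced by an arbitrary group of isometries, and the condition on $\pi_2$ is weakened.

**Theorem A** ($\pi_2$-finiteness for cocompact manifolds). *For each $n$ and $d>0$, there are only finitely many diffeomorphism types of complete simply connected Riemannian $n$-manifolds $X$ with*
$$|\sec_X|\le 1,\qquad \operatorname{diam}(X/\operatorname{Isom}(X))\le d,\qquad H^2(X;\mathbb Z)=0 .$$

Since $H^2(X;\mathbb Z)=\operatorname{Hom}(\pi_2(X),\mathbb Z)$, the last condition holds whenever $\pi_2(X)$ is finite or torsion. Thus Theorem A contains both (0.2.1) and Theorem 0.3. The manifold $X$ need not cover a closed manifold. When $X$ is itself closed, no bound on its diameter is required.

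The theorem fails if $\pi_2(X)=\mathbb Z$ is allowed (Example 4.1). It also fails without the upper curvature bound, because all linear $S^3$-bundles over $S^4$ admit non-negative curvature [GZ].

Our second result describes what happens when $H^2\neq0$.

**Theorem B** (Classification up to free torus actions). *For each $n$ and $d>0$, there are finitely many simply connected manifolds $E_j$, each with a smooth action of a torus $T_j$, with the following property. Let $X$ be a complete simply connected $n$-manifold with $|\sec_X|\le1$, and let $G\subset\operatorname{Isom}(X)$ be a closed subgroup with $\operatorname{diam}(X/G)\le d$. Assume that*

(B1) *$G$ is discrete, or*

(B2) *$H^2(X;\mathbb Z)$ has finite rank.*

*Then $X$ is diffeomorphic to $E_j/H$ for some $j$ and some subtorus $H\subset T_j$ acting freely, and $\dim H\le\operatorname{rank}H^2(X;\mathbb Z)$.*

Case (B1) includes the universal cover of every $M\in\mathcal M(n,d)$. So the classification (0.2.2) holds for universal covers with no assumption on $\pi_1(M)$ or $\pi_2(M)$, even though $\pi_2(M)$ may have infinite rank.

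By estimating the subtorus $H$, we answer the question of Rong and Yao with a quantitative bound.

**Theorem C** (Polynomial finiteness). *For each $n$ and $d>0$ there are constants $C$ and $\alpha$ with the following property. For $0<v\le1$, the universal covers of the manifolds $M\in\mathcal M(n,d)$ with*
$$\operatorname{vol}(B_1(\tilde p))\ge v\quad\text{for some }\tilde p\in\tilde M$$
*have at most $Cv^{-\alpha}$ diffeomorphism types. Those which also satisfy $\operatorname{rank}H^2(\tilde M;\mathbb Z)\le b$ have at most $Cv^{-b-n(n+1)/2}$ diffeomorphism types.*

In particular, for simply connected manifolds the number of types in Theorem 0.1 is polynomial in $1/v$. For $n\ge7$, $b\geq1$ and large $d$, the exponent cannot be smaller than $b+1$ (Example 4.1). It is therefore optimal up to an additive constant depending only on $n$.

**Corollary D.**

(D1) *For $M\in\mathcal M(n,d)$, the sequence of abstract groups $(\pi_q(M))_{q\ge2}$ has only finitely many possibilities.*

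(D2) *There is $\delta(n)>0$ such that, for all $d,\rho>0$, the closed $n$-manifolds with $\operatorname{Ric}_M\ge-(n-1)$, $\operatorname{diam}(M)\le d$ and*
$$d_{GH}\big(B_r(\tilde x),B_r^{\mathbb R^n}(0)\big)<\delta(n)r\qquad(\tilde x\in\tilde M,\ 0<r\le\rho)$$
*have finitely many universal covers up to diffeomorphism.*

For simply connected manifolds, finiteness of homotopy groups was proved in [Tu]. The case $\operatorname{Ric}\ge0$ of (D2) corresponds to [RY, (3.1.1)].

We do not know whether Theorem B holds when both (B1) and (B2) fail. Proposition 2.4 gives a weaker description that does hold in that case.

We now describe the proofs. The framework comes from [FR1] and [PT]: collapsed frame bundles fibre over finitely many manifolds $Y$, and torus bundles over a simply connected base are classified through $\pi_2$. From [RY] we take the idea of lifting the fibration to universal covers and splitting off a Euclidean factor. Three further steps are needed.

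First, a non-discrete group $G$ has a semisimple part, whose principal bundles are not controlled by $\pi_2$. We construct a $G$-equivariant map with bounded derivatives from $X$ to a symmetric space. Using it, we absorb the semisimple part into a closed manifold of bounded curvature and diameter (Proposition 2.3). The remaining group is solvable and contributes only a torus.

Second, the universal torus bundle used in [PT] would have an infinite-dimensional fibre when $H^2(\tilde Y;\mathbb Z)$ has infinite rank. Indeed, $\pi_2(Y)$ need not be finitely generated even as a $\pi_1(Y)$-module. We show that the connecting maps of all the fibrations over $Y$ nevertheless factor through one quotient of finite rank (Lemma 2.5). The curvature bound controls the eigenvalues of the monodromy, and Shirshov's theorem on polynomial identity algebras turns this into finite dimensionality. A related difficulty, concerning identities among relations, is treated in the non-collapsed setting in [Wa, §3.1] by means of the Baker–Campbell–Hausdorff formula. That paper also uses Abels's slice theorem, as we do.

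Third, a volume bound gives a bound on the covolume of the lattice defining $H$, and such lattices can be counted.

Section 1 collects the tools. Section 2 proves Theorems A and B, and Section 3 proves Theorem C and Corollary D. The examples are in the Appendix.

## 1. Preliminaries

The theorems are trivial for $n\le2$, so we assume $n\ge3$. A quantity is *bounded* if it is bounded in terms of $n$ and $d$; for derivatives, the bound may also depend on the order. A metric is *regular* if every $|\nabla^j\operatorname{Rm}|$ is bounded. The rank of an abelian group $A$ is $\dim_{\mathbb Q}(A\otimes\mathbb Q)$. A subscript $0$ on a Lie group denotes the identity component.

### a. Smoothing and nilpotent fibrations

**Theorem 1.1** (see [CFG, Theorem 1.12]). *A complete metric $g$ with $|\sec|\le1$ is $2$-bi-Lipschitz to a regular metric that is invariant under all isometries of $g$.*

Let $Z=\Gamma\backslash N$ be a nilmanifold, where $N$ is a simply connected nilpotent Lie group and $\Gamma$ is a lattice. We use Malcev's theory as presented in [Ra, Chapter II]. The group $\operatorname{Aff}(Z)$ consists of the diffeomorphisms that lift to maps $x\mapsto a\varphi(x)$ with $a\in N$ and $\varphi\in\operatorname{Aut}(N)$.

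A continuous family of such lifts starting at the identity commutes with $\Gamma$, so by Malcev rigidity it consists of right translations. Hence $\operatorname{Aff}(Z)_0$ is nilpotent, and its orbit maps onto $Z$ are coverings.

**Theorem 1.2** ([Fu1,2], [CFG]). *Let $K_1$ be a compact connected Lie group. Let $W_i$ be closed $l$-manifolds with uniform bounds on the diameter and on each $|\nabla^j\operatorname{Rm}|$. Suppose that $K_1$ acts isometrically on $W_i$ with uniformly bounded generating vector fields. Let $F_i$ be a component of the orthonormal frame bundle of $W_i$, with its canonical metric and its action of $K_1\times SO(l)$.*

*Then a subsequence of the $F_i$ converges equivariantly to a closed smooth Riemannian manifold $Y$. For large $i$ there are $K_1\times SO(l)$-equivariant smooth fibre bundles $f:F_i\to Y$ with the following properties, where $C$ is independent of $i$.*

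(1.2.1) *$|\nabla df|\le C$, and $C^{-1}|\xi|\le|df(\xi)|\le C|\xi|$ for $\xi$ orthogonal to the fibres.*

(1.2.2) *The fibre is a nilmanifold $Z=\Gamma\backslash N$, possibly a point. The structure group is $\operatorname{Aff}(Z)$, and $K_1\times SO(l)$ acts by maps that are affine on the fibres.*

(1.2.3) *The metric on each fibre is $C$-bi-Lipschitz to one induced by a left-invariant metric on $N$ for which $|[\xi,\eta]|\le C|\xi||\eta|$.*

The smoothness of $Y$ is proved in [Fu1]. The fibration is given by [CFG, Theorem 2.6], which allows any compact group of isometries. The affine structures of [CFG, §3] are canonical, hence invariant under that group. Property (1.2.3) comes from the invariant metric of [CFG, §4]: its fibres have bounded curvature, and a left-invariant metric on $N$ has scalar curvature $-\frac14\sum|[e_a,e_b]|^2$ in an orthonormal basis.

We use Theorem 1.2 in the following form: *for given $K_1$, $l$ and bounds, finitely many manifolds $Y$ and one constant $C$ serve for all $W$.* Indeed, arguing by contradiction, each limit $Y$ has an equivariant Gromov–Hausdorff neighbourhood in which the conclusion holds with one constant. By compactness, finitely many of these neighbourhoods suffice.

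**Lemma 1.3.** *Let $f:F\to Y$ satisfy (1.2.1). Let $\sigma(s,\cdot):[0,1]\to Y$ be a smooth family of paths, and let $\tilde\sigma(s,\cdot)$ be a smooth family of horizontal lifts. Then*
$$|\partial_s\tilde\sigma(s,1)|\le C'\Big(|\partial_s\tilde\sigma(s,0)|+\max_t|\nabla_s\partial_t\sigma|\Big),$$
*where $C'$ depends only on $C$, $\dim F$ and $\max|\partial_t\sigma|$.*

*Proof.* The horizontal lift is $h=df^*(df\,df^*)^{-1}$, so (1.2.1) bounds $h$ and $\nabla h$. The field $J=\partial_s\tilde\sigma$ satisfies
$$\nabla_tJ=(\nabla_Jh)(\partial_t\sigma)+h(\nabla_s\partial_t\sigma).$$
The estimate follows from Gronwall's inequality. ∎

### b. Equivariant principal bundles

Let $K$ be a compact, connected, simply connected Lie group. An action of $K$ on a connected manifold lifts uniquely to every covering. Let $B$ be a simply connected $K$-manifold, not necessarily compact. A principal bundle over $B$ is *equivariant* if it carries a lift of the $K$-action that commutes with the structure group.

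For a principal bundle $Q\to B$ whose structure group is a torus $T$, let
$$e_Q:\pi_2(B)\to\pi_1(T)$$
be the connecting map. Since $H^2(B;\pi_1T)=\operatorname{Hom}(\pi_2B,\pi_1T)$, the map $e_Q$ classifies $Q$, and every homomorphism occurs. Moreover $\pi_2(Q)=\ker e_Q$, and $Q$ is simply connected exactly when $e_Q$ is onto.

The next lemma goes back to [St] and [HY]. We include a proof that covers non-compact $B$.

**Lemma 1.4.** *Every principal torus bundle $Q\to B$ can be made equivariant. Any two lifts of the $K$-action are conjugate by a gauge transformation.*

*Proof.* Averaging over $K$ preserves de Rham classes, so $Q$ has a connection $\theta$ with $K$-invariant curvature. Since $B$ is simply connected, connections with equal curvature are gauge equivalent. Hence each $g\in K$ is covered by an automorphism of $(Q,\theta)$, unique up to $T$.

The pairs consisting of $g$ and such an automorphism form a closed subgroup $\hat K$ of $K\times\operatorname{Isom}(Q)$, where $Q$ carries a connection metric over a $K$-invariant metric on $B$. The Lie group $\hat K$ is a central extension of $K$ by $T$. As $K$ is compact and simply connected, the extension has exactly one splitting. This gives a lift.

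Given two lifts, choose invariant connections $\theta_1$ and $\theta_2$ for them. By averaging, their curvatures differ by the differential of a $K$-invariant $1$-form on $B$. Add this form to $\theta_2$, and then conjugate the second lift by a gauge transformation, so that $\theta_1=\theta_2$. Both lifts now come from the unique splitting of $\hat K$. ∎

**Lemma 1.5.** *Let $U\to B$ be an equivariant principal bundle whose structure group is connected and solvable. Then the universal cover $\tilde U$ is $K$-equivariantly diffeomorphic over $B$ to $Q\times\mathbb R^m$. Here $Q\to B$ is a simply connected equivariant principal torus bundle, and $K$ acts trivially on $\mathbb R^m$.*

*Proof.* The map $\tilde U\to B$ is an equivariant principal bundle for a connected covering group $L$ of the structure group. A maximal compact subgroup $T\subset L$ is a torus, and $L/T\cong\mathbb R^m$.

Abels's theorem [Ab] says that a manifold with a smooth proper action of a connected Lie group admits a smooth equivariant map to the quotient of that group by a maximal compact subgroup. Applied to $K\times L$, it gives a $K$-invariant, $L$-equivariant map $\tilde U\to L/T$. The preimage $Q$ of the base coset is a $K$-invariant reduction of the structure group to $T$. Translating $Q$ by a smooth section of $L\to L/T$ gives the diffeomorphism $Q\times L/T\to\tilde U$. ∎

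### c. Two finiteness results from algebra

**Theorem 1.6** (Shirshov; see [Row, §4.2]). *Let an associative algebra over a field be finitely generated and satisfy a polynomial identity. If every word in the generators is algebraic over the field, then the algebra is finite-dimensional.*

Any product of real matrix algebras of size at most $p$ satisfies the standard identity of degree $2p$. So Theorem 1.6 applies to its finitely generated $\mathbb Q$-subalgebras.

**Theorem 1.7** (Schmidt [Sc]). *For $h\ge1$, the number of primitive sublattices of $\mathbb Z^r$ whose covolume in their real span is at most $h$ is at most $C(r)h^r$.*

## 2. Proof of Theorems A and B

Throughout this section, $X$ is a complete simply connected $n$-manifold with $|\sec_X|\le1$, and $G$ is a closed group of isometries with $\operatorname{diam}(X/G)\le d$. We replace the metric by the regular one of Theorem 1.1, and $G$ by its orientation-preserving subgroup. The diameter of $X/G$ remains bounded. The group $G$ acts freely and properly on the oriented frame bundle $P$ of $X$.

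### d. Reduction to a closed manifold

Let $V$ be a manifold of bounded dimension with a global frame $\tau_1,\dots,\tau_p$, which we declare orthonormal. Write $[\tau_a,\tau_b]=\sum_c c_{ab}^c\tau_c$. We call the frame *bounded* if the functions $c_{ab}^c$ and all their iterated $\tau$-derivatives are bounded. By the structure equations, the canonical frame of $P$ is bounded. It is also $G$-invariant.

**Lemma 2.1.** *Suppose that $G$ acts freely and properly on $V$ and preserves a bounded frame. Then every generating vector field $\xi$ of the action satisfies $|\nabla^j\xi|\le C_j|\xi|$ pointwise, with $C_j$ bounded. The quotient metric on $V/G$ is regular.*

*Proof.* By Koszul's formula, the Christoffel symbols of the frame and all their derivatives are bounded. So $V$ is regular.

Write $\xi=\sum\xi^a\tau_a$. The equations $[\xi,\tau_b]=0$ read
$$\tau_b(\xi^c)=\sum_a c_{ab}^c\,\xi^a .$$
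Differentiating repeatedly gives the first assertion.

Fix $x\in V$, and choose a basis of generating fields that is orthonormal at $x$. The orthogonal projection onto the tangent spaces of the orbits is expressed through these fields and the inverse of their Gram matrix. So all its covariant derivatives at $x$ are bounded. O'Neill's formula now bounds the curvature of $V/G$ and all its derivatives. ∎

Let $\mathfrak g$ be the Lie algebra of $G$ and put $\mathfrak s=\mathfrak g/\operatorname{rad}\mathfrak g$. Let $S$ and $R$ be the image and the kernel of the adjoint action $G\to\operatorname{Aut}(\mathfrak s)$. The group $R_0$ is solvable, and $S$ is open in $\operatorname{Aut}(\mathfrak s)$. There are finitely many semisimple Lie algebras of dimension at most $n(n+1)/2$, and $\operatorname{Aut}(\mathfrak s)$ has finitely many components. Hence there are finitely many possibilities for $(\mathfrak s,S)$.

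The space $\Sigma$ of inner products on $\mathfrak s$ is a Hadamard manifold on which $GL(\mathfrak s)$ acts by isometries. Let $\Sigma'\subset\Sigma$ consist of the inner products $-\kappa(\cdot,\vartheta\,\cdot)$, where $\kappa$ is the Killing form and $\vartheta$ is a Cartan involution. This is the standard totally geodesic embedding of the symmetric space of $\mathfrak s$. The group $S$ acts transitively on $\Sigma'$. Fix $o\in\Sigma'$; its stabilizer $S_o$ is compact.

**Lemma 2.2.** *There is a smooth $G$-equivariant map $u:X\to\Sigma'$ such that $du$ and all its covariant derivatives are bounded.*

*Proof.* For $p\in P$ over $x\in X$, define an inner product on $\mathfrak g$ by
$$h_x(\xi,\eta)=\langle\xi(p),\eta(p)\rangle .$$
It does not depend on $p$, because $SO(n)$ acts isometrically on $P$ and commutes with $G$. The map $x\mapsto h_x$ is $G$-equivariant. By Lemma 2.1,
$$e^{-Cd(x,y)}h_x\le h_y\le e^{Cd(x,y)}h_x$$
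with $C$ bounded. The same inequalities hold for the quotient inner products on $\mathfrak s$. These therefore define an equivariant map $X\to\Sigma$ with bounded Lipschitz constant. The nearest point projection $\Sigma\to\Sigma'$ is $1$-Lipschitz and $S$-equivariant. Let $u_0:X\to\Sigma'$ be the composition.

We mollify $u_0$ as in [Ka]. Fix a smooth radial probability density on $\mathbb R^n$ with small support, and regard it as a measure on each $T_xX$. Let $u(x)$ be the centre of mass of its image under $u_0\circ\exp_x$. Then $u$ is equivariant.

To estimate $u$ near $x_0$, pull the metric and $u_0$ back to a ball of fixed radius in $T_{x_0}X$. In these normal coordinates, all derivatives of the metric are bounded. The point $u(x)$ minimizes a function
$$q\longmapsto\int d^2(q,u_0(y))\,k(x,y)\,dy,$$
where $k$ is smooth with bounded derivatives. The Hessian in $q$ is at least $2$. All derivatives in $(x,q)$ are bounded for $q$ at bounded distance from $u_0(x_0)$, and $u(x)$ lies at bounded distance from that point. The implicit function theorem gives the required bounds. ∎

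**Proposition 2.3.** *Put $K_1=SO(n)\times S^3$. There is a $K_1$-equivariant principal $R$-bundle $P'\to W$ with the following properties.*

(2.3.1) *$W$ is a closed connected manifold of bounded dimension $l\ge3$, with a regular metric of bounded diameter. The group $K_1$ acts on $W$ isometrically, with bounded generating fields.*

(2.3.2) *$K_1$ acts freely on $P'$, and $X\cong(P'/K_1)\times\mathbb R^a$ for some $a$.*

*Proof.* Since $G$ is transitive on $\Sigma'$, the map $u$ is a submersion. Put $X'=u^{-1}(o)$. The orbit map $G\to\Sigma'\cong\mathbb R^a$ has a smooth section, and translating $X'$ by it gives $X\cong X'\times\mathbb R^a$. In particular $X'$ is connected and simply connected.

Regard $u$ also as a map on $P$, and set
$$V=\{(p,s)\in P\times S:\ u(p)=s\cdot o\}.$$
This is the pullback of the principal $S_o$-bundle $S\to\Sigma'$. Give it the pullback of the canonical $S$-invariant connection. The group $G$ acts diagonally on $V$, freely and properly.

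The horizontal lifts of the frame fields $\tau_a$ of $P$, together with the fundamental fields of a fixed basis of the Lie algebra of $S_o$, form a $G$-invariant frame of $V$. Its structure functions are those of $P$, constants, and the components of the curvature of the connection. The last are fixed quadratic expressions in the functions $s^{-1}du(\tau_a)\in T_o\Sigma'$. By Lemma 2.2 the frame is bounded, so $V/G$ is regular by Lemma 2.1.

The group $SO(n)$ acts on $V$ through $P$. This action is isometric and commutes with $G$. It is generated by members of the frame, because $u$ is $SO(n)$-invariant.

Each $G$-orbit in $V$ meets the set $\{s=1\}=P|_{X'}$ in exactly one $R$-orbit. Thus $P|_{X'}\to V/G$ is an $SO(n)$-equivariant principal $R$-bundle. In particular $V/G$ is connected.

The fibres of $V/G\to X/G$ are the orbits of the compact group $SO(n)\times S_o$, so $V/G$ is compact. This group belongs to a finite list and has bounded generating fields, so each orbit is covered by boundedly many unit balls. Lifting paths from $X$ horizontally shows that every point of $V/G$ is at bounded distance from a given orbit. Hence the connected manifold $V/G$ is covered by boundedly many balls of bounded radius, and so has bounded diameter.

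Finally put $W=(V/G)\times S^3$ and $P'=P|_{X'}\times S^3$, with $S^3$ acting on itself by translations. The extra factor serves only to ensure $l\ge3$. ∎

### e. Torus bundles over finitely many bases

Apply Theorem 1.2 to $W$. We obtain an equivariant bundle $f:F\to Y$, where $F$ is a component of the frame bundle of $W$. Let $K$ be the universal covering group of $K_1\times SO(l)$; it is compact. The group $K$ and the $K$-manifold $Y$ belong to a finite list depending only on $n$ and $d$.

Put $B=\tilde Y$. Let $\partial:\pi_2(B)=\pi_2(Y)\to\Gamma$ be the connecting map of $f$.

**Proposition 2.4.** *There is a simply connected equivariant principal torus bundle $Q\to B$ with the following properties.*

(2.4.1) *All $K$-stabilizers in $Q$ are equal to one finite central subgroup $D$, and $X\cong(Q/K)\times\mathbb R^m$ for some $m$.*

(2.4.2) *If $G$ is discrete, then $\ker e_Q=\ker\partial$.*

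*Proof.* The affine isomorphisms from $Z$ to the fibres of $f$ form an equivariant principal $\operatorname{Aff}(Z)$-bundle over $Y$. A component of its pullback to $B$ is an equivariant principal $\operatorname{Aff}(Z)_0$-bundle. Evaluation at a point of $Z$ makes this component a covering of $F$. So Lemma 1.5 gives
$$\tilde F\cong Q_1\times\mathbb R^{m_1},$$
equivariantly and over $B$, where $Q_1\to B$ is a simply connected equivariant torus bundle. Note that $\ker e_{Q_1}$ and $\ker\partial$ are both the image of $\pi_2(\tilde F)$ in $\pi_2(B)$.

Next let $U$ be a component of $P'\times_W\tilde F$. It is an equivariant principal $R_0$-bundle over $\tilde F$. Lemma 1.5 gives
$$\tilde U\cong Q_2\times\mathbb R^{m_2},$$
where $Q_2\to\tilde F$ is a simply connected equivariant torus bundle.

The subgroup $\pi_2(\tilde F)=\ker e_{Q_1}$ is a direct summand of $\pi_2(B)$, because the quotient is free abelian. So $e_{Q_2}$ extends to $\pi_2(B)$. By Lemma 1.4, $Q_2$ is equivariantly the pullback of an equivariant torus bundle $Q_3\to B$. With $Q=Q_1\times_BQ_3$ we obtain
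$$\tilde U\cong Q\times\mathbb R^{m_1+m_2},$$
where $K$ acts only on the first factor. In particular $Q$ is simply connected. If $G$ is discrete, then $R_0$ is trivial and $Q=Q_1$. This proves (2.4.2).

It remains to identify $\tilde U/K$. The pullback to $P'$ of the full frame bundle of $W$ is a principal $K_1\times O(l)$-bundle over $X'=P'/K_1$, and $\tilde U$ covers a component of it. Since $X'$ is simply connected, the fibres of the bundle $\tilde U\to X'$ are connected. They are therefore single $K$-orbits, and $\tilde U/K=X'$.

An element of $K$ that fixes a point of $\tilde U$ lies in the finite central kernel of $K\to K_1\times SO(l)$. It then acts as a deck transformation with a fixed point, so it acts trivially. Together with (2.3.2), this proves (2.4.1). ∎

### f. The connecting maps factor through a group of finite rank

**Lemma 2.5.** *Let $Y$ be a closed Riemannian manifold. Let $f_i:F_i\to Y$, $i\in I$, be any family of bundles whose fibres are nilmanifolds $Z_i=\Gamma_i\backslash N_i$ of dimension at most $p$, and which satisfy (1.2.1) with the same constant. Let $\partial_i:\pi_2(Y)\to\Gamma_i$ be the connecting maps. Then $\pi_2(Y)/\bigcap_i\ker\partial_i$ has finite rank.*

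*Proof.* Triangulate $Y$, and let $Y^1$ be the $1$-skeleton. The group $\Phi=\pi_1(Y^1)$ is free and finitely generated. The group $\pi_2(Y,Y^1)$ is generated by the $\Phi$-translates of the classes $\sigma_1,\dots,\sigma_q$ of the $2$-cells [Ha, Lemma 4.38].

*Step 1: extending $\partial_i$ to $\pi_2(Y,Y^1)$.* Fix $i$ and drop it from the notation. Put $F^1=f^{-1}(Y^1)$. Since $\pi_2(Y^1)=0$, there is an exact sequence
$$1\to\Gamma\to\pi_1(F^1)\to\Phi\to1 .$$
Choose a splitting $s$. For $w\in\Phi$, let $a(w)\in\operatorname{Aut}(\Gamma)$ be conjugation by $s(w)$.

Consider the boundary homomorphism
$$\beta:\pi_2(Y,Y^1)\cong\pi_2(F,F^1)\to\pi_1(F^1).$$
For $g\in\pi_1(F^1)$ it satisfies $\beta(f_*(g)\cdot\sigma)=g\beta(\sigma)g^{-1}$. In particular $\Gamma$ commutes with the image of $\beta$.

Put $\bar\sigma=f_*\beta(\sigma)\in\Phi$, and define
$$c(\sigma)=s(\bar\sigma)\beta(\sigma)^{-1}\in\Gamma .$$
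Then
$$c(\sigma\sigma')=s(\bar\sigma)\,c(\sigma')\,\beta(\sigma)^{-1}=c(\sigma)c(\sigma'),\qquad c(w\cdot\sigma)=a(w)\big(c(\sigma)\big).$$
If $\sigma$ comes from $\pi_2(Y)$, then $\bar\sigma=1$ and $\beta(\sigma)=\partial\sigma$. Hence $c(\sigma)=(\partial\sigma)^{-1}$, and $\partial\sigma$ is central in $\Gamma$.

*Step 2: the monodromy algebra is finite-dimensional.* Each $a_i(w)$ extends to an automorphism of the Lie algebra $\mathfrak n_i$. It preserves the lattice spanned by $\log\Gamma_i$, so its characteristic polynomial has integer coefficients.

On $\mathfrak n_i/[\mathfrak n_i,\mathfrak n_i]=H_1(Z_i;\mathbb R)$, the map $a_i(w)$ is induced by horizontal transport along a smooth loop in $Y$ that depends only on $w$. By Lemma 1.3, this transport is $L(w)$-Lipschitz, with $L(w)\geq1$ independent of $i$. It therefore has norm at most $L(w)$ for the stable norm on $H_1(Z_i;\mathbb R)$.

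Each successive quotient of the lower central series of $\mathfrak n_i$ is a quotient of a tensor power of $\mathfrak n_i/[\mathfrak n_i,\mathfrak n_i]$. So all eigenvalues of $a_i(w)$ on $\mathfrak n_i$ have modulus at most $L(w)^p$. Thus, for fixed $w$, only finitely many characteristic polynomials occur. Their product annihilates
$$\mathbf a(w)=(a_i(w))_i\in\prod_i\operatorname{End}(\mathfrak n_i).$$
By Theorem 1.6, the $\mathbb Q$-algebra $\mathcal A$ generated by $\mathbf a(\Phi)$ is finite-dimensional.

*Step 3: conclusion.* Put $\mathbf c=(c_i)_i:\pi_2(Y,Y^1)\to\prod_iN_i$. Let $\mathfrak l\subset\prod_i\mathfrak n_i$ be the Lie $\mathbb Q$-subalgebra generated by the spaces $\mathcal A\cdot\log\mathbf c(\sigma_j)$, $1\le j\le q$. It is finitely generated and nilpotent of class at most $p$, so $\dim_{\mathbb Q}\mathfrak l<\infty$.

By the Baker–Campbell–Hausdorff formula, $\exp\mathfrak l$ is a group. It contains every $\mathbf c(w\cdot\sigma_j)$, hence the whole image of $\mathbf c$. By Step 1, the map $\sigma\mapsto(\log\partial_i\sigma)_i$ is an additive homomorphism from $\pi_2(Y)$ into $\mathfrak l$. Its kernel is $\bigcap_i\ker\partial_i$. ∎

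*Proof of Theorem B.* There are finitely many possibilities for the data $(K,Y,D,m)$ in Proposition 2.4. Fix one of them, and consider all pairs $(X,G)$ that have these data and satisfy (B1) or (B2). We construct one manifold $E$ for all these pairs.

Let $Q$ range over their torus bundles, and put
$$A=\pi_2(B)\Big/\bigcap_Q\ker e_Q .$$
We claim that $A\cong\mathbb Z^r$ for some finite $r$. Homomorphisms to $\mathbb Z$ separate the points of $A$, so it suffices to show that finitely many of them do.

If all the groups $G$ are discrete, then $A$ has finite rank by (2.4.2) and Lemma 2.5. Since $A$ is torsion-free, we can choose homomorphisms to $\mathbb Z$ successively, each lowering the rank of the common kernel, until that kernel is zero.

Otherwise some $X$ satisfies (B2). Since $\pi_2(K/D)=0$ and $\pi_1(K/D)=D$, the group $\pi_2(Q)=\ker e_Q$ is a subgroup of finite index in $\pi_2(X)$. Writing $T_Q$ for the structure group of $Q$, we get
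$$\operatorname{rank}\operatorname{Hom}(\pi_2(B),\mathbb Z)\le\operatorname{rank}H^2(X;\mathbb Z)+\dim T_Q .\tag{2.6}$$
So $\operatorname{Hom}(A,\mathbb Z)$ has finite rank, and a maximal independent subset of it separates the points of $A$. This proves the claim.

Let $T=(A\otimes\mathbb R)/A$. Let $\hat E\to B$ be the equivariant principal $T$-bundle whose connecting map is the projection $\pi_2(B)\to A$. It is simply connected. Each $e_Q$ factors through a surjection $A\to\pi_1(T_Q)$, which induces a surjection $T\to T_Q$ with connected kernel $\hat H$. By Lemma 1.4, $\hat E/\hat H\cong Q$ equivariantly.

The group $D$ acts trivially on $Q$, hence on $B$. So it acts on $\hat E$ by gauge transformations with values in $\hat H$. These have finite order and are therefore constant. They define a homomorphism $\zeta:D\to T$, which is independent of $Q$ and has image in every $\hat H$.

A $K$-stabilizer in $\hat E$ is contained in $D$, so it equals $\ker\zeta$. Hence
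$$E=(\hat E/K)\times\mathbb R^m$$
is a simply connected manifold, and the torus $T/\zeta(D)$ acts on it.

Suppose that $h\in\hat H$ fixes a point of $\hat E/K$, say $xh=gx$ with $x\in\hat E$ and $g\in K$. Then $g$ fixes the image of $x$ in $Q$, so $g\in D$ and $h=\zeta(g)$. Thus the subtorus $H=\hat H/\zeta(D)$ acts freely on $E$, and
$$E/H\cong(Q/K)\times\mathbb R^m\cong X .$$
Finally, the homotopy sequence of $E\to X$ gives
$$0\to\pi_2(E)\to\pi_2(X)\to\mathbb Z^{\dim H}\to0 .\tag{2.7}$$
Hence $\dim H\le\operatorname{rank}H^2(X;\mathbb Z)$. ∎

*Proof of Theorem A.* Apply Theorem B with $G=\operatorname{Isom}(X)$. Condition (B2) holds and $H$ is trivial. So $X$ is diffeomorphic to one of the $E_j$. ∎

## 3. Proof of Theorem C and Corollary D

Let $M\in\mathcal M(n,d)$, and smooth its metric by Theorem 1.1. In place of Proposition 2.3 we may take $W=M$, $P'=\tilde M$ and $R=\pi_1(M)$, with $K_1$ trivial. The rest of Section 2 applies unchanged. Now $K=\operatorname{Spin}(n)$ and $\dim F=n(n+1)/2$.

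Fix one of the finitely many sets of data $(K,Y,D,m)$, together with the group $A\cong\mathbb Z^r$ and the manifold $E$ constructed above. In this section, the positive constants $c$ and $C$ may depend on these data, but not on $M$ or $v$.

Give the fibre $Z=\Gamma\backslash N$ over the base point $y_0\in Y$ the left-invariant metric of (1.2.3). The group $\Lambda=\partial\pi_2(Y)$ is central in $\Gamma$, hence in $N$. Via $\log$, we regard it as a lattice in a central subspace $\mathfrak t\subset\mathfrak n$. Let $\nu$ be its covolume, with $\nu=1$ if $\Lambda=0$.

**Lemma 3.1.** *For each $\sigma\in\pi_2(Y)$ we have $|\log\partial\sigma|\le C(\sigma)$.*

*Proof.* Represent $\sigma$ by a smooth map $[0,1]^2\to Y$ that sends the boundary to $y_0$. Lift the paths $\sigma(s,\cdot)$ horizontally from one point of $Z$. Their endpoints form a loop in $Z$ representing $(\partial\sigma)^{\pm1}$. By Lemma 1.3 and (1.2.3), the length of this loop is at most a constant depending on $\sigma$.

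Since $\partial\sigma$ is central, we obtain a path $x(s)$ in $N$ of the same length from the identity to $(\partial\sigma)^{\pm1}$. The Magnus expansion writes $\log x(1)$ as a sum of iterated integrals of brackets of $x^{-1}x'$, with universal coefficients. Only brackets of length at most $\dim N$ occur. The bound on brackets in (1.2.3) finishes the proof. ∎

**Lemma 3.2.** *If $\operatorname{vol}(B_1(\tilde p))\ge v$ for some $\tilde p\in\tilde M$ in the original metric, then $\nu\ge cv$.*

*Proof.* The fibre of $\tilde F\to B$ over a lift $b_0$ of $y_0$ is $\Lambda\backslash N$. Fix $\rho>0$ smaller than half the injectivity radius of $Y$. Horizontal transport along radial geodesics identifies the preimage of $B_\rho(b_0)$ with $B_\rho(b_0)\times(\Lambda\backslash N)$. By Lemma 1.3, the differentials of this identification and of its inverse have norm at most $C$.

Let $z$ be a point of the fibre over $b_0$, and fix $\varepsilon>0$ so small that $B_\varepsilon(z)\subset\tilde F$ lies over $B_\rho(b_0)$. Then $\operatorname{vol}(B_\varepsilon(z))$ is at most $C$ times the volume of a ball of radius $C$ in $\Lambda\backslash N$.

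The projection $\Lambda\backslash N\to N/\exp\mathfrak t$ is a Riemannian submersion whose fibres are flat tori of volume $\nu$. Its base has bounded structure constants, hence bounded curvature. Therefore
$$\operatorname{vol}(B_\varepsilon(z))\le C\nu .$$

On the other hand, every point of $\tilde M$ is at bounded distance from a translate of $\tilde p$. By the Bishop–Gromov inequality, every ball of radius $\varepsilon/2$ in $\tilde M$ has volume at least $cv$. The map $\tilde F\to\tilde M$ is a Riemannian submersion whose fibres are $\operatorname{Spin}(n)$ or $SO(n)$ with a fixed metric. So $\operatorname{vol}(B_\varepsilon(z))\ge cv$. ∎

*Proof of Theorem C.* By (2.4.2), the map $\partial$ induces a surjection $\varphi:A\to\Lambda$. Its kernel determines the subtorus $H$, and hence the diffeomorphism type of $\tilde M\cong E/H$. This kernel is the annihilator of the primitive sublattice
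$$\varphi^*(\Lambda^*)\subset A^*=\mathbb Z^r .$$

Apply Lemma 3.1 to fixed lifts to $\pi_2(Y)$ of a basis of $A$. It shows that the linear extension $\varphi:\mathbb R^r\to\mathfrak t$ has norm at most $C$. The dual lattice $\Lambda^*$ has covolume $1/\nu$. By Lemma 3.2,
$$\operatorname{covol}\big(\varphi^*(\Lambda^*)\big)\le C/\nu\le C'/v .$$
By Theorem 1.7, there are at most $Cv^{-r}$ such sublattices. Summing over the finitely many sets of data proves the first assertion.

Suppose that the fixed data occur for some $M$ with $\operatorname{rank}H^2(\tilde M;\mathbb Z)\le b$. Then (2.6) gives
$$r\le b+\dim Z\le b+n(n+1)/2 .$$
This proves the second assertion. ∎

*Proof of Corollary D.* Write $\tilde M\cong E_j/H$ as in Theorem B. Then $\pi_q(M)\cong\pi_q(E_j)$ for $q\ge3$. By (2.7), $\pi_2(M)\cong\pi_2(E_j)\oplus\mathbb Z^{\dim E_j-n}$. This proves (D1).

For (D2) we use the smoothing result of [HKRX, Theorem 1.6, Lemma 1.11 and Remark 1.13]. For a suitable $\delta(n)$, the Ricci flow on $M$ exists up to a time $t=t(n,\rho)>0$. At that time the following hold:

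- $|\operatorname{Rm}|\le1/t$;
- balls of radius $\sqrt t$ in $\tilde M$ have volume at least $c(n)t^{n/2}$;
- points at initial distance at most $\sqrt t$ are at distance at most $2\sqrt t$.

The last property bounds the diameter in terms of $n$, $d$ and $\rho$. After rescaling, Theorem C applies. ∎

## 4. Appendix. Examples

Both examples use the standard collapse of circle bundles. Let $Y$ be a fixed closed Riemannian manifold, and let $t\ge1$. Suppose that a principal circle bundle over $Y$ has a connection whose curvature satisfies $|\omega|+|\nabla\omega|\le C(Y)t$. Give the total space the connection metric with fibres of length $1/t$. Its curvature and diameter are then bounded in terms of $Y$, and its volume is $\operatorname{vol}(Y)/t$.

**Example 4.1** (The exponent in Theorem C). Let $b\ge1$, and let $Y$ be the connected sum of $b+1$ copies of $\mathbb{CP}^3$. Let $x_0,\dots,x_b$ be the standard basis of $H^2(Y;\mathbb Z)$. For primes $p_0<\dots<p_b\le t$, let $M$ be the circle bundle with Euler class $e=\sum p_jx_j$.

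Since $e$ is primitive, $M$ is a simply connected $7$-manifold with $\pi_2(M)=\mathbb Z^b$. The Gysin sequence gives
$$H^4(M;\mathbb Z)=H^4(Y;\mathbb Z)\big/\big(e\cdot H^2(Y;\mathbb Z)\big)=\bigoplus_j\mathbb Z/p_j .$$
So different sets of primes give different homotopy types.

After a fixed rescaling, these manifolds lie in $\mathcal M(7,d(b))$ and their unit balls have volume at least $c(b)/t$. For large $t$, their number is at least $c(b)(t/\log t)^{b+1}$. Hence the exponent in Theorem C cannot be smaller than $b+1$. Products with flat tori give the same conclusion for all $n\geq7$. The case $b=1$ shows that Theorem A fails if $\pi_2(X)=\mathbb Z$ is allowed.

**Example 4.2** (Fixing the fundamental group does not give finiteness of $M$). Let $Y=S^2\times T^4$. Let $x$ generate $H^2(S^2;\mathbb Z)$, and let $y_1,\dots,y_4$ be a basis of $H^1(T^4;\mathbb Z)$. For $k\ge1$, let $M_k$ be the circle bundle with Euler class $x+\eta_k$, where $\eta_k=y_1y_2+k\,y_3y_4$.

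The connecting map $\pi_2(Y)\to\pi_1(S^1)$ is an isomorphism. So $\pi_1(M_k)=\mathbb Z^4$ and $\pi_2(M_k)=0$. By the Gysin sequence, the torsion subgroup of $H^4(M_k;\mathbb Z)$ is
$$H^4(T^4;\mathbb Z)/(\eta_k^2)=\mathbb Z/2k .$$
Thus, for some $d$, the class $\mathcal M(7,d)$ contains infinitely many homotopy types with $\pi_2=0$ and the same fundamental group. All of them have universal cover $S^3\times\mathbb R^4$.
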